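\documentclass{article}
\usepackage{amsmath,amsfonts,amssymb,amsthm}
\usepackage{geometry}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}{Lemma}[section]
\newtheorem{proposition}[lemma]{Proposition}
\newtheorem{definition}[lemma]{Definition}
\newtheorem{remark}{Remark}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\T}{\mathbb{T}}
\newcommand{\ep}{\epsilon}
\newcommand{\ii}{\mathrm{i}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cJ}{\mathcal{J}}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\cS}{\mathcal{S}}
\newcommand{\pf}[1]{\noindent\underline{Proof of #1.}\ }
\newcommand{\cqfd}{\mbox{}\nolinebreak\hfill\rule{2mm}{2mm}\par\medskip}

\title{FINITE TIME BLOW-UP FOR A COLLISIONLESS GYROKINETIC MODEL.}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

{\noindent \bf Abstract.}\hspace{0.1in}
We consider the two-dimensional gyrokinetic equation for the ions of a strongly magnetized plasma, closed by electro-neutrality, with neither collisions nor forcing. We prove that it has $C^\infty$ solutions which become singular in finite time. The gradient of the distribution function and every H\"older norm of the electric field blow up. The initial datum may be taken positive and arbitrarily close to a Maxwellian. The singularity is produced by an infinite chain of echoes due to the finite Larmor radius, each of which prepares the next one at a much smaller scale.

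\section{Introduction.}

In the core of a tokamak, the ions turn so fast around the magnetic lines that they behave like charged rings. The Debye length is much smaller than the radius of these rings, so the Poisson equation is replaced by an electro-neutrality equation, which has no smoothing effect. Hauray and Nouri \cite{HN} raised the question of the well-posedness of such models. After adding a Fokker-Planck operator, they obtained global weak solutions and short time uniqueness for the dynamics perpendicular to the magnetic field. We show here that without this operator the model is not globally well posed for smooth data, however small.

The unknown $f(t,x,u)$ depends on the gyro-center $x\in\T^2=(\R/2\pi\Z)^2$ and on the Larmor radius $u\ge0$. On $\Omega=\T^2\times\R^+$, the collisionless model of \cite{GHN,HN} reads
\begin{gather}
\partial_t f+\nabla_x^\perp (J_u\Phi)\cdot\nabla_x f=0, \label{eq:gk}\\
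\Phi-\Phi*H_T=T(\rho[f]-1), \label{eq:qn}\\
\rho[f](x)=2\pi\int_0^\infty J_uf(x,u)\,u\,du=\int_{\R^2}f(x+\vec u,|\vec u|)\,d\vec u. \label{eq:rho}
\end{gather}
Here $\nabla^\perp=(-\partial_2,\partial_1)$, and $J_u$ is the average over circles of radius $u$. It is the Fourier multiplier $J^0(|n|u)$, where $J^0$ is the Bessel function of order zero. The constant $T>0$ is the temperature, and the convolution with $H_T$ is the multiplier
\[
\hat H_T(n)=\frac2T\int_0^\infty J^0(|n|u)^2e^{-u^2/T}u\,du .
\]
It is convenient to treat the more general closure
\begin{equation}\label{eq:m}
\Phi=\Phi[f]:=m(D)\rho[f],\qquad m:\Z^2\to(0,\infty)\ \text{even},\qquad |m(n)-1|\le \frac{C}{1+|n|}.
\end{equation}
Up to a constant factor, it contains \eqref{eq:qn} and the closure of the standard two-dimensional $\delta f$ model \cite[(2.5)--(2.6)]{Plunk}.

\medskip
We refer to \cite{FS,GHN} for the derivation of finite Larmor radius models. When the Debye length is comparable to the Larmor radius, Giorgi and Hauray \cite{GH} proved global well-posedness for a two-dimensional model. Under electro-neutrality, the motion parallel to the magnetic field is ill posed in general \cite{BN} and locally well posed for Penrose stable data \cite{HKR}. To our knowledge, it was not known whether smooth solutions of \eqref{eq:gk}--\eqref{eq:rho} are global. In physics this system is the basic example of nonlinear perpendicular phase mixing \cite{DH} and of the entropy cascade \cite{Schek,Plunk}. The scaling laws of \cite{Plunk} give a turnover time $\ell^{1/3}$ at the scale $\ell$, which suggests that arbitrarily small scales can be reached in finite time.

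\medskip
We shall use the following notation.
\begin{itemize}
\item $U[f](x,u)=\nabla_x^\perp J_u\Phi[f]$ is the drift. Unless otherwise stated, a \emph{solution} is a real $C^\infty$ solution of \eqref{eq:gk}, \eqref{eq:rho}, \eqref{eq:m} which vanishes for $u\ge2$. It represents a perturbation of a homogeneous equilibrium, and has no sign.
\item For a function on $\Omega$, the norm $C^j$ involves derivatives in both $x$ and $u$. We also set
\[
\|f\|_r=\int_0^\infty\|f(\cdot,u)\|_{H^r}\,u^{1/2}du,\quad
\Gamma[f]=\int_0^\infty\|\nabla_xf(\cdot,u)\|_\infty du,\quad
\Lambda_v[f]=\sup_{u\ge v}\|\nabla_xU[f](\cdot,u)\|_\infty .
\]
\item $e_\theta=(\cos\theta,\sin\theta)$ and $\langle z\rangle=(1+|z|^2)^{1/2}$.
\item $\chi$ is a smooth even function on $\R$, nonincreasing on $\R^+$, equal to $1$ on $[-1,1]$ and supported in $[-2,2]$.
\end{itemize}

Our main result is the following.

\begin{theorem}\label{thm:main}
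Let $m$ satisfy \eqref{eq:m}. There are $t^*\in(0,1]$ and a solution $f\in C^\infty([0,t^*)\times\Omega)$, vanishing to infinite order at $u=0$, such that for every $\alpha\in(0,1)$,
\begin{equation}\label{eq:blowup}
\limsup_{t\to t^*}\|\nabla_xf(t)\|_\infty=\infty,\qquad
\limsup_{t\to t^*}\|\nabla\Phi(t)\|_{C^\alpha}=\infty,\qquad
\int_0^{t^*}|\nabla^2\Phi(t,0)|\,dt=\infty .
\end{equation}
It is the only solution with initial datum $f(0)$. Moreover $\nabla\Phi$ is bounded, and $f(t,\cdot,u)$ is bounded in $C^\alpha(\T^2)$ uniformly in $t<t^*$ and $u$, for every $\alpha<1$.
\end{theorem}

For the physical model it has the following consequence.

\begin{theorem}\label{thm:small}
Let $T>0$ and $F(u)=(\pi T)^{-1}e^{-u^2/T}$. There is $f_\star\in C^\infty(\Omega)$, vanishing for $u\ge2$ and to infinite order at $u=0$, with the following property. For every small enough $\gamma>0$, the system \eqref{eq:gk}--\eqref{eq:rho} with initial datum $F+\gamma f_\star$ has a unique smooth solution on $[0,1/\gamma)$. This solution is positive and satisfies \eqref{eq:blowup} with $t^*=1/\gamma$.
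\end{theorem}

\begin{remark}
The data are smooth functions of $(x,\vec u)\in\T^2\times\R^2$. After multiplication by a Maxwellian in the parallel velocity, the solutions of Theorem \ref{thm:small} solve the three-dimensional collisionless model in a uniform magnetic field, which therefore also has singular solutions. We do not claim that the blow-up is stable or generic. It is also milder than the turbulent cascade of \cite{Plunk}, for which $f$ is expected to have only $1/6$ of a derivative.
\end{remark}

Let us describe the mechanism. By \eqref{eq:rho}, $\rho[f](x)$ is the integral of $f$ over the cone $\{(x',u):|x'-x|=u\}$. A thin oscillating sheet in $\Omega$ therefore creates almost no field as long as it is tangent to no such cone. It is transported passively, and a hyperbolic flow can make it exponentially thinner. The drift depends on $u$, so it can also tilt the sheet. When the sheet passes through a position of very high contact with one cone, a short and intense field appears at the vertex. We call this an \emph{echo}. The echo has almost no effect on the sheet, whose rings average it out, but it acts fully on rings of much smaller radius. With two sheets we can prescribe it to be, approximately, any sum of two time dependent shear flows. We choose a flow which stretches two new sheets at the smaller scale and brings them into contact with their own cone. The contact is made exact by Brouwer's theorem, and the process is repeated.

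The general plan of adding finer and finer layers, each amplified by the previous one, comes from the work of C\'ordoba, Mart\'\i nez-Zoroa and Zheng \cite{CMZ,CMZZ}. Sequences of exact solutions of this kind have recently given unforced blow-up from smooth data for the Euler and porous media equations \cite{OAI,Zheng,Dai}. The amplification used here is of a different nature. It is a finite Larmor radius analogue of the plasma echo \cite{GOM}. Chains of echoes for the Vlasov-Poisson system are studied in \cite{MV,Bed,Luo}, where they affect the large time behavior. The selection of finitely many parameters by a topological argument is also classical in blow-up constructions, see for instance \cite{MZ}.

\medskip
Section \ref{sec:model} constructs the flow that each echo has to reproduce. Section \ref{sec:lemmas} contains the a priori estimates. Section \ref{sec:prep} shows that an approximation of this flow prepares two sheets, and Section \ref{sec:echo} that prepared sheets produce the next echo. The theorems are proved in Section \ref{sec:proof}. Two properties of the gyro-average are proved in the appendix.

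\section{Construction of the model flow.}\label{sec:model}

Each step of the construction depends on an even integer $k\ge1000$, which is the order of contact, and on a large number $B$. We set
\begin{equation}\label{eq:param}
\begin{gathered}
M=B^5,\qquad \lambda=e^M,\qquad \eta=\lambda^{-1/k},\qquad L=\eta^{-1/100},\qquad \mu=\eta^{-2},\\
\eta_1=\eta L^{-2},\qquad \tau_1=(\lambda\eta_1)^{-1},\qquad a=(\lambda\eta)^{-1},\qquad \ep=B^{-\log B}.
\end{gathered}
\end{equation}
A sheet will have amplitude $a$, and its frequency will grow from $\mu$ to $\lambda$. The zone of contact has size $\eta$ in angle and $\eta_1$ in radius. The time scale of the echo is $\tau_1$.

The constants $c,C>0$ may depend on $m$, on $k$ and on the order of the derivatives considered. They never depend on $B$. We write $X\preceq Y$, or $X=O_\preceq(Y)$, if $|X|\le e^{CB^2}Y$. A quantity is \emph{negligible} if it is bounded by $C_A\lambda^{-A}$ for every $A$. We assume $B\ge B_0(k)$, and increase $B_0(k)$ finitely many times. Note that $e^{CB^2}L^{-c}\to0$, $\ep^cM^C\to0$ and $\eta/\ep\to0$ as $B\to\infty$.

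In this section the variables are $(s,y,w)\in\R\times\R^2\times[0,3]$. The \emph{flow of} a potential $\Psi(s,y)$ is the flow of
\[
\dot y=\nabla^\perp J_w\Psi(s,y),\qquad \dot w=0.
\]
For a graph $y_2=h(y_1,w)$ we write $h_1=\partial_{y_1}h$, $h_w=\partial_wh$ and
\[
Q[h]=1+h_1^2-h_w^2 .
\]
The graph is tangent to a cone $|y-y^0|=w$ only at points where $Q[h]=0$.

The contacts will take place on the cone $|y|=w$, at the radii and angles
\[
(w_1,\theta_1)=(1,\pi/4),\qquad (w_2,\theta_2)=(2,3\pi/4).
\]
Let $c_i=w_i\cos\theta_i$ and $N_i=(c_i,w_i)$. Let $d$ be the distance from $(y_1,w)$ to $\{N_1,N_2\}$, and let $\cJ h$ be the vector of all derivatives of $h$ of order at most $k+1$ at $N_1$ and $N_2$. For a potential $\Psi(y)$, the radial velocity on the cone is $V(\theta,w)=e_\theta\cdot(\nabla^\perp J_w\Psi)(we_\theta)$. We put
\[
\cL\Psi=\Big(\nabla\Psi(0),\ \big((V,\partial_\theta V,\partial_wV)(\theta_i,w_i)\big)_{i=1,2}\Big)\in\R^8,\qquad
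\cL_*=\big(0,(0,0,1),(0,0,1)\big).
\]
By Lemma \ref{lem:onto}, we can fix $A_*\in C_c^\infty(\R)$ with $\cL(A_*(y_1))=\cL_*$. We can also fix potentials $\Psi^1,\dots,\Psi^8$, each the sum of a $C_c^\infty$ function of $y_1$ and of a $C^\infty_c$ function of $y_2$, whose images by $\cL$ form the canonical basis. We write $C_*(y_1,w)=J_wA_*'(y_1)$.

\subsection{The stretching flow.}

Let $A_0(0)=0$ and $A_0'(y_1)=y_1\chi(y_1/R_0)$, with $R_0\ge13$. Define
\[
b(y_1,w)=\operatorname{sign}(y_1)\Big(2\int_0^{y_1}J_wA_0'\Big)^{1/2}.
\]
The flow of $A_0(y_1)-y_2^2/2$ is $\dot y_1=y_2$, $\dot y_2=bb_1$, and it preserves the graph of $b$. The function $b$ is smooth and bounded with all its derivatives. For $R_0$ large enough, fixed from now on,
\begin{equation}\label{eq:b}
b=y_1\ \text{ for }|y_1|\le10,\qquad 0\le b_1\le1,\qquad |b_w|\le\tfrac12 .
\end{equation}
Indeed, $J_wA_0'=y_1$ for $|y_1|\le R_0-3$. For $y_1\ge0$ we have $J_wA_0'\ge0$ and $J_wA_0''\le1$, hence $(J_wA_0')^2\le b^2$ by integration. Finally $|bb_w|\le2\|\partial_wJ_wA_0\|_\infty\le w\|A_0''\|_\infty$, which does not depend on $R_0$, and $|b|\ge R_0-3$ wherever $b_w\ne0$.

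\subsection{The resonant position.}

\begin{lemma}\label{lem:target}
There are compact intervals $W_i$ centered at $w_i$, of length at most $1/2$, numbers $\delta_0\in(0,1/2)$ and $\delta_1>0$, and a smooth function $h_*$ on $\R\times W$, where $W=W_1\cup W_2$, with the following properties.
\begin{itemize}
\item[i)] $h_*=b$ for $|y_1|\ge3$. Near $N_i$, the graph of $h_*$ has the polar equation
\begin{equation}\label{eq:contact}
|y|=w-w(\theta-\theta_i)^k-(w-w_i)^{k+1}.
\end{equation}
\item[ii)] $2\delta_0|\partial_wC_*|\le1/4$, and $Q[h_*+sC_*]\ge c\min(1,d^k+|s|)$ for $-2\delta_0\le s\le0$.
\item[iii)] The bound $Q[h(s)]\ge c\min(1,d^k+|s|)$ holds on $[-\delta_0,0]$ for every $h(s,y_1,w)$ such that $\cJ(h(0)-h_*)=0$ and, on that interval,
\begin{equation}\label{eq:close}
\|h(s)-h_*-sC_*\|_{C^{k+2}}+\|\partial_sh(s)-C_*\|_{C^1(|y_1|\le3)}\le\delta_1 .
\end{equation}
\end{itemize}
\end{lemma}

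\pf{Lemma \ref{lem:target}}
Write \eqref{eq:contact} as $H:=|y|-w+D(\theta,w)=0$. Near $N_i$ this defines a graph $h^i$, and
\[
(\partial_{y_2}H)^2Q[h^i]=|\nabla_yH|^2-H_w^2=2D_w-D_w^2+|y|^{-2}D_\theta^2,\qquad
D_w=(\theta-\theta_i)^k+(k+1)(w-w_i)^k .
\]
Thus $Q[h^i]\ge cd^k$ near $N_i$. Let $0\le\chi_i(y_1)\le1$ be a cutoff equal to $1$ near $c_i$, with small support. Let $\tilde h^i(y_1)$ be smooth, equal to $h^i(\cdot,w_i)$ near that support and to $y_1$ near $\pm3$. For $|y_1|\le3$ and $w\in W_i$, set
\[
h_*=\tilde h^i(y_1)+\chi_i(y_1)\big(h^i(y_1,w)-h^i(y_1,w_i)\big).
\]
On the line $w=w_i$ we have $Q[h_*]\ge Q[h^i]$ on the support of $\chi_i$, and $Q[h_*]\ge3/4$ elsewhere. Hence $Q[h_*]\ge c\min(1,d^k)$ if the $W_i$ are short enough.

At $N_i$ we have $\nabla h_*=(-\cos\theta_i,1)/\sin\theta_i$. The radial velocity of $A_*(y_1)$ is $V=\sin\theta\,C_*(w\cos\theta,w)$. Therefore, at $N_i$ and $s=0$,
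\[
\partial_sQ[h_*+sC_*]=-2\,\partial_wV/\sin^2\theta_i=-4 .
\]
Choose $d_0$, then $\delta_0$, then $\delta_1$ small. For $d\ge d_0$, the lower bounds in ii) and iii) follow by continuity. For $d\le d_0$, we have $\partial_sQ\le-1$ in both cases. Moreover, in iii), Taylor's formula gives $|Q[h(0)]-Q[h_*]|\le C\delta_1d^{k+1}$. This proves the lemma. \cqfd

\subsection{Steering a graph with two families of shears.}

A potential is \emph{split} if it has the form $A_1(s,y_1)+A_2(s,y_2)$, where each $\partial_{y_i}A_i(s,\cdot)$ is the sum of a linear function and of a $C_c^\infty$ function.

\begin{lemma}\label{lem:steer}
Let $\delta>0$. There is a smooth split potential $\Psi^{\rm II}_{p^1}$, compactly supported in $0<s<1$ and affine in a parameter $p^1$, such that the following holds for $p^1$ small. Its flow carries the graph of $b$ through graphs with bounded derivatives and $Q\ge c$. Its time one map preserves $y_1$. The final graph is $h_{p^1}-2\delta_0C_*$, where
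\[
\|h_{p^1}-h_*\|_{C^{k+2}}\le\delta,\qquad \cJ(h_{p^1}-h_*)=p^1 .
\]
\end{lemma}

\pf{Lemma \ref{lem:steer}}
Let $h^\flat=(1-\chi(y_1/4))b$ and $h^\dagger=h_*-2\delta_0C_*$. Along the two segments $[b,h^\flat]$ and $[h^\flat,h^\dagger]$ we have $Q\ge c$. Indeed, $|h_w|\le3/4$ on the first segment, and also on the second one for $|y_1|\ge4$. For $|y_1|\le4$, we use $Q[th^\dagger]=1-t^2+t^2Q[h^\dagger]$. Consequently there is $\delta_2>0$ with the following property: a graph which is $\delta_2$-close in $C^1$ to this path is sent, by any linear map of $y$ which is $\delta_2$-close to the identity, to a graph with bounded slopes and $Q\ge c$.

The potentials $y_1^2$ and $y_2^2$, multiplied by bump functions of time, generate the vertical and horizontal linear shears, independently of $w$. For $\nu$ close to $1$, the matrix $\Delta_\nu=\operatorname{diag}(1/\nu,\nu)$ is a product of four small shears. Indeed, if $1+\alpha\beta=1/\nu$, then
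\[
\Delta_\nu=\begin{pmatrix}1&\alpha\\0&1\end{pmatrix}\begin{pmatrix}1&0\\\beta&1\end{pmatrix}
\begin{pmatrix}1&-\alpha\nu\\0&1\end{pmatrix}\begin{pmatrix}1&0\\-\beta/\nu&1\end{pmatrix}.
\]
A potential $A(y_1)$ generates $\Sigma:y\mapsto(y_1,y_2+J_wA'(y_1))$, and
\begin{equation}\label{eq:conj}
\Delta_\nu^{-1}\Sigma\Delta_\nu(y)=\big(y_1,\,y_2+J_{\nu w}\varphi(y_1)\big),\qquad \varphi=\nu^{-1}A'(\cdot/\nu).
\end{equation}
Let $\cS$ be the span of the functions $J_{\nu w}\varphi(y_1)$, with $\varphi\in C_c^\infty(\R)$ and $\nu$ so close to $1$ that all the intermediate linear maps are $\delta_2$-close to the identity. By Lemma \ref{lem:dense}, $\cS$ is dense in $C_0^{k+2}(\R\times W)$. In particular $\cJ$ has a linear right inverse $\mathcal I$ with values in $\cS$.

Approximate $h^\flat-b$ and $h^\dagger-h^\flat$, which have compact support, by $P^1,P^2\in\cS$. After a small correction of $P^2$ by means of $\mathcal I$, we have $\cJ(b+P^1+P^2-h^\dagger)=0$. We add $P^1/n$ to the graph $n$ times, then $P^2/n$ also $n$ times, and finally $\mathcal Ip^1$. Each addition is a finite composition of maps \eqref{eq:conj}. If the approximations are good enough, $n$ is large and $p^1$ is small, all the intermediate graphs are of the type described in the first paragraph. We run the elementary shears on disjoint subintervals of $(0,1)$. \cqfd

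\subsection{The complete flow.}

Let $s_a=1+\log(\lambda/\mu)$, $s_0=s_a+3$ and $s_1=s_0+\delta_0$. Take two smooth functions $\phi_1,\phi_3$ with values in $[0,1]$:
\begin{itemize}
\item $\phi_1$ is supported in $[0,s_a]$, equals $1$ on $[1,s_a-1]$, has integral $\log(\lambda/\mu)$, and has derivatives bounded independently of $B$;
\item $\phi_3$ is independent of $B$, is supported in $(-2,2)$, equals $1$ on $[-\delta_0,\delta_0]$, and satisfies $\int_{-\infty}^0\phi_3=2\delta_0$.
\end{itemize}
For $p=(p^1,p^2)$ with $p^2\in\R^8$, the \emph{model potential of type $(k,B)$} is
\begin{equation}\label{eq:model}
\Psi_p^0=\phi_1(s)\Big(A_0(y_1)-\frac{y_2^2}2\Big)+\Psi^{\rm II}_{p^1}(s-s_a,y)+\phi_3(s-s_0)\Big(A_*(y_1)+\sum_{l=1}^8p^2_l\Psi^l\Big).
\end{equation}
It is split, and it vanishes for $s\le0$. The three terms act on disjoint time intervals, which we call phases I, II and III. Let $h_p^0(s)$ be the image of the graph of $b$ by its flow, and let
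\[
G^0(p)=\big(\cJ(h_p^0(s_0)-h_*),\ \cL\Psi_p^0(s_0)-\cL_*\big).
\]
This map is smooth near $0$ and does not depend on $B$. Its second component is $p^2$, and $G^0(p^1,0)=(p^1,0)$. So $G^0(0)=0$ and $DG^0(0)$ is invertible.

We fix $\delta$ small in Lemma \ref{lem:steer}, and then a small closed ball $\cP$ of center $0$ and radius $r_0$, both depending only on $k$. In this way, for all $p\in\cP$:
\begin{itemize}
\item[(M1)] $h_p^0(s)$ is a graph with bounded derivatives for $s\le s_1$, and $Q[h_p^0(s)]\ge c$ for $s\le s_0-\delta_0$.
\item[(M2)] $h_p^0(s_0+\cdot)$ satisfies \eqref{eq:close} with $\delta_1/2$ in place of $\delta_1$.
\item[(M3)] On each trajectory, $|y_1(s)-y_1(s_a)|\le1/2$ for $s_a+1\le s\le s_1$.
\item[(M4)] $|p-DG^0(0)^{-1}G^0(p)|\le r_0/2$.
\end{itemize}

\section{Some useful lemmas.}\label{sec:lemmas}

\subsection{Regularizing properties of the gyro-average.}

As in \cite{HN}, each gyro-average gains half a derivative.

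\begin{lemma}\label{lem:reg}
If $f$ vanishes for $u\ge2$, then for every $r\ge 0$,
\begin{equation}\label{eq:reg}
\|\rho[f]\|_{H^{r+1/2}}+\|\Phi[f]\|_{H^{r+1/2}}+\|\Phi[f]-\rho[f]\|_{H^{r+3/2}}\le C\|f\|_r .
\end{equation}
For every $\Phi$, we have $\|\nabla J_u\Phi\|_{H^r}\le Cu^{-1/2}\|\Phi\|_{H^{r+1/2}}$. If $f$ is supported in $v\le u\le2$ and $r>2$, then
\begin{equation}\label{eq:sob}
\Gamma[f]+\Lambda_{v/2}[f]\le C_rv^{-1/2}\|f\|_r .
\end{equation}
\end{lemma}

\pf{Lemma \ref{lem:reg}}
We have $|J^0(z)|\le C\langle z\rangle^{-1/2}$, see \cite{Watson}. Hence $|J^0(|n|u)|\le C(u\langle n\rangle)^{-1/2}$ if $n\ne0$ or $u\le2$. The claims follow from Minkowski's inequality, from \eqref{eq:m} and from the Sobolev embedding. \cqfd

\subsection{Stability and propagation of regularity.}

\begin{lemma}\label{lem:energy}
\begin{itemize}
\item[i)] Let $f$ be a solution. Let $f^a$ be smooth, vanish for $u\ge 2$, and satisfy \eqref{eq:gk} with a given smooth potential $\Phi^a$. Then
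\begin{equation}\label{eq:L2}
\Big|\frac d{dt}\|f-f^a\|_0\Big|\le C\,\Gamma[f^a]\,\big(\|f-f^a\|_0+\|\Phi[f^a]-\Phi^a\|_{H^{1/2}}\big).
\end{equation}
\item[ii)] Let $\partial_tf+U\cdot\nabla_xf=0$, where $U(t,x,u)$ is any smooth field. For each $u$ and each integer $j\ge1$,
\begin{equation}\label{eq:Hj}
\Big|\frac d{dt}\|f\|_{H^j}\Big|\le C_j\big(\|\nabla_xU\|_\infty\|f\|_{H^j}+\|\nabla_xf\|_\infty\|U\|_{H^j}\big).
\end{equation}
In particular, a solution supported in $v\le u\le2$ satisfies
\begin{equation}\label{eq:tame}
\Big|\frac d{dt}\|f\|_j\Big|\le C_j\big(\Gamma[f]+\Lambda_v[f]\big)\|f\|_j .
\end{equation}
\item[iii)] In ii), assume that the time interval has length at most $1$, and that $\int|\nabla_xU|\,dt\le X$ along each trajectory in the support of $f$. Then for all $t,t'$,
\begin{equation}\label{eq:Cj}
\|f(t)\|_{C^j}\le C_j\,e^{C_jX}\big(1+\sup_t\|U\|_{C^j}\big)^{C_j}\|f(t')\|_{C^j}.
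\end{equation}
\end{itemize}
\end{lemma}

\pf{Lemma \ref{lem:energy}}
The difference $f-f^a$ solves
\begin{equation}\label{eq:diff}
(\partial_t+U[f]\cdot\nabla_x)(f-f^a)=-\nabla^\perp J_u(\Phi[f]-\Phi^a)\cdot\nabla_xf^a .
\end{equation}
We perform the $L^2_x$ estimate at fixed $u$, use Lemma \ref{lem:reg}, and integrate against $u^{1/2}du$. This gives \eqref{eq:L2}. Inequality \eqref{eq:Hj} is the usual energy estimate with Moser's commutator inequality \cite[Chapter 3]{MB}. It gives \eqref{eq:tame} because $u^{1/2}\|U[f]\|_{H^j}\le C\|f\|_j$. For \eqref{eq:Cj}, differentiate the characteristic equation in $(x,u)$. Each derivative of the flow solves a linear equation with matrix $\nabla_xU$, whose source is a polynomial in derivatives of $U$ and in lower order derivatives of the flow. \cqfd

\subsection{Local solutions.}

We fix a nonnegative mollifier on $\R^3$, supported in the unit ball. We denote by $S_B$ the corresponding convolution in $(x,u)$ at the scale $e^{-B}$.

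\begin{lemma}\label{lem:local}
\begin{itemize}
\item[i)] A smooth datum supported in $0<v\le u\le2$ generates a unique solution, forward and backward in time. It can be continued as long as $\|f\|_3$ is bounded.
\item[ii)] There are constants $K_j$, depending only on $j$ and $m$, with the following property. Let $B\ge1$, and let $f$ be a solution on a subinterval of $[0,1]$, supported in $v\le u\le2$, with $\int(\Gamma[f]+\Lambda_v[f])\,dt\le B$. Assume that at some time $f=S_Bf^\sharp$ with $|f^\sharp|\le e^B$. Then $\|f(t)\|_{C^j}\le e^{K_jB}$ for all $t$ and $j$.
\end{itemize}
\end{lemma}

\pf{Lemma \ref{lem:local}}
Let $f^{n+1}$ be the datum transported by $U[f^n]$. By \eqref{eq:sob} and \eqref{eq:Hj},
\[
\Big|\frac d{dt}\|f^{n+1}\|_j\Big|\le C_{j}v^{-1/2}\big(\|f^n\|_3\|f^{n+1}\|_j+\|f^{n+1}\|_3\|f^n\|_j\big).
\]
So the sequence is bounded for $j=3$, and then for every $j$, on an interval which depends only on $v$ and on the norm $\|\cdot\|_3$ of the datum. It converges for $\|\cdot\|_0$ by the proof of \eqref{eq:L2}. The limit potential is smooth in $x$, so the drift and the limit $f$ are smooth in $(x,u)$. Regularity in time follows from the equation, and uniqueness from \eqref{eq:L2}.

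In ii), we have $\|S_Bf^\sharp\|_{C^j}\le C_je^{(j+1)B}$. Then \eqref{eq:tame} gives $\|f(t)\|_j\le e^{C_jB}$. Hence $\|U[f]\|_{C^j}\le C_j\|\Phi[f]\|_{C^{j+1}}\le e^{C_j'B}$, and we conclude with \eqref{eq:Cj}. \cqfd

\section{Preparation of the sheets.}\label{sec:prep}

A \emph{frame} consists of a time $t_b\ge0$, two scales $\tau,\ell$ and a rotation $R$. It defines the variables $(s,y,w)$ and the rescaled potential $\Psi$ by
\[
t=t_b+\tau s,\qquad x=\ell Ry,\qquad u=\ell w,\qquad \Psi(s,y)=\tau\ell^{-2}\Phi(t,x).
\]
The characteristics of \eqref{eq:gk} become the trajectories of the flow of $\Psi$. We put $\mathcal D=\{|y|\le M^2\}$ and $\chi_{\mathcal D}=\chi(4|y|/M^2)$.

\begin{definition}\label{def:stage}
A solution $f$ on $[0,t_b+\tau s_1]\subset[0,1]$ is \emph{$B$-controlled} in a frame if $e^{-B}\le\tau\le1$, $e^{-B}\le\ell\le B^{-20}$, and there are $v\ge8\ell$ and $t_-\in[0,t_b]$ such that:
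\begin{itemize}
\item[(C1)] $f$ is supported in $v\le u\le2-1/B$, and $\|f(t)\|_{C^j}\le e^{K_jB}$ for all $t$ and $j$;
\item[(C2)] $\int(\Gamma[f]+\Lambda_{v/2}[f])\,dt\le B$ on the whole interval, and $\int_0^{t_-}\|\nabla^2\Phi\|_\infty dt\le B$;
\item[(C3)] $\int_{(t_--t_b)/\tau}^0\|\nabla\Psi(s)\|_{C^1(\mathcal D)}\,ds\le1$.
\end{itemize}
A \emph{stage of type $(k,B)$} is a family $(f_p)_{p\in\cP}$ of solutions, $B$-controlled in a common frame, continuous in $p$ for every $C^j$ norm, and such that
\begin{equation}\label{eq:stage}
\|\nabla\Psi_p(s)-\nabla\Psi_p^0(s)\|_{C^{k+4}(\mathcal D)}\le\ep,\qquad 0\le s\le s_1 .
\end{equation}
\end{definition}

The next definition describes a family of graphs, labeled by $\zeta$, on which the new sheets will be placed. The function $\xi$ is a Lagrangian coordinate along these graphs, and $\omega$ measures the distance between neighboring graphs.

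\begin{definition}\label{def:prep}
A $B$-controlled solution, with $\delta_0\le s_0\le2M$ and $s_1=s_0+\delta_0$, is \emph{prepared of type $(k,B)$} if there are smooth functions $h,\xi$ of $(s,y_1,w,\zeta)\in[0,s_1]\times\R\times W\times[-\eta,\eta]$, with $\omega:=\partial_\zeta h>0$, such that:
\begin{itemize}
\item[(P1)] $|\nabla\Psi|\le C\langle y\rangle$ and $|\nabla^2\Psi|\le C$ on $[0,s_1]\times\mathcal D$, and $\cL\Psi(s_0)=\cL_*$.
\item[(P2)] The parts $\{|\xi|\le3\}$ of the graphs $y_2=h$ lie in $\{|y|\le CM\}$. They are carried by the flow of $\Psi$, and $\xi,\zeta$ are constant along the trajectories.
\item[(P3)] $|h_1|+|h_w|\le C$ and $c\mu/\lambda\le\omega\le C$. All the derivatives of positive order of $h$, $\xi$ and $\log\omega$ in $(y_1,w,\zeta)$ are $\preceq1$. In the \emph{neck} $\{|s-s_0|\le\delta_0,\ |y_1|\le5\}$, we have $\omega\le C\mu/\lambda$ and $|\xi|\le1$.
\item[(P4)] For $\zeta=0$, we have $\cJ(h(s_0)-h_*)=0$, and $Q[h(s)]\ge c\min(1,d^k+s_0-s)$ for $0\le s\le s_0$.
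\item[(P5)] Either $t_b=0$, or $h=b+\zeta$ and $\xi=y_1$ at $s=0$.
\end{itemize}
\end{definition}

The constants in this definition are fixed once and for all, as those provided by the next two statements. Thus they depend only on $m$, $k$ and the order of differentiation, and they do not deteriorate during the iteration.

\begin{proposition}\label{prop:prep}
For $B\ge B_0(k)$, every stage of type $(k,B)$ contains a prepared solution of type $(k,B)$.
\end{proposition}

\begin{lemma}\label{lem:start}
For $B\ge B_0(k)$, there is a prepared solution of type $(k,B)$ with $t_b=0$.
\end{lemma}

\pf{Proposition \ref{prop:prep}}
After subtracting a function of time from $\Psi_p$, we may assume that $\Psi_p=\Psi_p^0$ at $y=0$. Let
\[
\psi=J_w\big(\Psi_p^0+\chi_{\mathcal D}(\Psi_p-\Psi_p^0)\big),\qquad \tilde U=\nabla^\perp\psi .
\]
On $\R^2\times W$, the field $\tilde U$ is $C\ep$-close in $C^{k+4}$ to the model drift. By (C1), all its derivatives of positive order in $(y,w)$ are $\preceq1$. Let $h(s,\cdot,\cdot,\zeta)$ be the image of the graph of $b+\zeta$ by the flow of $\tilde U$, and let $\xi$ be the initial abscissa of the trajectory. As long as the image is a graph, we have, with $\beta=\tilde U_1(s,y_1,h,w)$,
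\begin{equation}\label{eq:h}
\partial_sh=\partial_{y_1}\big[\psi(s,y_1,h,w)\big],\qquad
(\partial_s+\beta\partial_{y_1})\xi=0,\qquad
(\partial_s+\beta\partial_{y_1})\log\omega=-\beta_1 .
\end{equation}

\emph{The slope in phase I.} Let $z=h-b$. Along the trajectories,
\[
\dot z=-\phi_1b_1z+O(\ep),\qquad
\dot z_1=-\phi_1\big(2b_1z_1+z_1^2+b_{11}z\big)+O\big(\ep(1+z_1^2)\big).
\]
Initially $|z|\le\eta\le\ep$ and $z_1=0$. Since $b_1\ge0$ and $s_a\le M$, we get $|z|+|z_1|\le C\ep M^2$. So the image remains a graph, and
\begin{equation}\label{eq:beta}
\beta=\phi_1b+O(\ep M^2),\qquad \beta_1=\phi_1b_1+O(\ep M^2).
\end{equation}
In particular, $\exp(-\int\beta_1\,ds)\le C$ on every piece of trajectory.

\emph{Higher derivatives.} Order the derivatives $\partial^\alpha$ in $(y_1,w,\zeta)$ by increasing length and, for a given length, by decreasing number $\alpha_1$ of derivatives in $y_1$. If $\partial^\alpha$ is neither the identity nor $\partial_{y_1}$, the first equation in \eqref{eq:h} gives
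\[
(\partial_s+\beta\partial_{y_1})\partial^\alpha h+(\alpha_1+1)\beta_1\,\partial^\alpha h=R_\alpha .
\]
Here $R_\alpha$ is a polynomial in the derivatives of $\tilde U$ of order $1$ to $|\alpha|$, and in the derivatives of $h$ of positive order which precede $\partial^\alpha h$. The integrating factor is bounded. By induction, the derivatives of $h$ of order $1$ to $k+3$ are bounded by $M^C$, and those of any positive order are $\preceq1$. The same induction applies to $\xi$ and $\log\omega$, with $\alpha_1$ in place of $\alpha_1+1$. By interpolation, for each $\zeta$,
\[
\|z\|_{C^{k+2}(\R\times W)}\le\ep^{1/(k+3)}M^C=o(1)\qquad\text{as }B\to\infty .
\]

\emph{Phases II and III.} They last a bounded time, during which the derivatives of the model drift are bounded. By continuous dependence for ordinary differential equations and (M1), the surfaces remain graphs, with
\begin{equation}\label{eq:o1}
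\|h(s,\cdot,\cdot,\zeta)-h_p^0(s)\|_{C^{k+2}}=o(1)
\end{equation}
uniformly in $s\le s_1$, $\zeta$ and $p$. Thus $|\beta_1|\le C$, and the bounds on the higher derivatives extend up to $s_1$.

By \eqref{eq:beta}, $|\beta|\le C$ in phase I. So the trajectories with $|\xi|\le3$ stay in $\{|y|\le CM\}$, where $\tilde U$ is the true drift. This proves (P2).

By \eqref{eq:b}, \eqref{eq:h} and \eqref{eq:beta}, we have $-\int\phi_1-C\le\log\omega\le C$. By (M3), a trajectory which reaches the neck has $|y_1|\le6$ at the time $s_a$. Followed backward through phase I, it stays in $|y_1|\le7$, where $b=y_1$. Therefore $\log\omega=-\int\phi_1+O(1)$ and $\xi=o(1)$ on it. Since $\int\phi_1=\log(\lambda/\mu)$, this proves (P3). Property (P5) and the bounds in (P1) are clear.

\emph{Choice of $p$.} The map
\[
G(p)=\big(\cJ(h(s_0,\cdot,\cdot,0)-h_*),\ \cL\Psi_p(s_0)-\cL_*\big)
\]
is continuous on $\cP$, and $G-G^0=o(1)$ by \eqref{eq:stage} and \eqref{eq:o1}. By (M4), the map $p\mapsto p-DG^0(0)^{-1}G(p)$ sends $\cP$ into itself. Brouwer's theorem gives $p$ with $G(p)=0$. For this $p$, the two equalities in (P1) and (P4) hold. The lower bound in (P4) follows from (M1) and \eqref{eq:o1} when $s\le s_0-\delta_0$. For the remaining times it follows from Lemma \ref{lem:target} iii), whose hypothesis holds by (M2), \eqref{eq:o1} and the equation for $h$. \cqfd

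\pf{Lemma \ref{lem:start}}
Take $t_b=t_-=0$, $\tau=1$, $\ell=B^{-20}$, $R=I$ and $s_0=\delta_0$. Let $\Phi$ be the periodization of $\ell^2A_*(x_1/\ell)$. Fix a nonzero $\chi_0\in C_c^\infty(1/2,1)$ with $\chi_0\ge0$, and define
\[
\hat f(n,u)=\frac{\hat\Phi(n)\,J^0(|n|u)\,\chi_0(u)}{2\pi\, m(n)\int J^0(|n|u')^2\chi_0(u')\,u'du'} .
\]
By the asymptotics of $J^0$, the denominator is at least $c/\langle n\rangle$. Hence $\Phi[f]=\Phi$ and $\|f\|_{C^j}\le C_j\ell^{1-j}$. Since $f$ does not depend on $x_2$, it is a stationary solution. The function $A_*$ does not depend on $k$, so we may enlarge the constants $K_j$ once and for all to obtain (C1) with $v=1/2$. Conditions (C2) and (C3) are clear. On $\mathcal D$ we have $\Psi=A_*(y_1)$. By Lemma \ref{lem:target} ii), properties (P1)--(P5) hold with
\[
h=h_*+(s-s_0)C_*+\zeta\mu/\lambda,\qquad \xi=y_1/5 .
\]
\cqfd

\section{The echo.}\label{sec:echo}

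This section is devoted to the proof of the following statement.

\begin{proposition}\label{prop:echo}
Let $B\ge B_0(k)$, and let $\bar f$ be prepared of type $(k,B)$, with potential $\bar\Phi$. Let $k'\in\{k,k+2\}$ and $B'=e^{B^2}$. There is a stage of type $(k',B')$ in the frame
\[
t_b'=t_b+\tau s_0,\qquad \tau'=\tau\tau_1,\qquad \ell'=\ell/\lambda,\qquad R'=R\,R_{\pi/4},
\]
where $R_{\pi/4}$ is the rotation of angle $\pi/4$, with $t_-'=t_b'-L\tau'$. Its time interval is contained in that of $\bar f$. Each of its members $f$, with potential $\Phi$, satisfies:
\begin{itemize}
\item[a)] $\|f-\bar f\|_{C^j}\le\lambda^{-1/3}$ on $[0,t_b]$ for $j\le k/4$, if $t_b>0$;
\item[b)] $\|\Phi-\bar\Phi\|_{C^2}\le\lambda^{-1}$ on $[t_b,t_-']$, and $\|\nabla_xf(t_-')\|_\infty\ge\eta^{-1/2}$;
\item[c)] $\|\nabla\Phi-\nabla\bar\Phi\|_\infty+\sup_u\|f-\bar f\|_{C^{1-3/k}(\T^2)}\le\eta^{1/2}$ at all times.
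\end{itemize}
\end{proposition}

Primes refer to the new frame and to the type $(k',B')$. Note that $M'=e^{5B^2}\preceq1$ and $\ep'=e^{-B^4}$. The two frames are related by
\[
s=s_0+\tau_1s',\qquad y=Y/\lambda,\qquad y_i'=Y\cdot e_{\theta_i}\quad(i=1,2).
\]
We fix $p\in\cP'$, and write the new model potential as $A_1(s',y_1')+A_2(s',y_2')$. All the estimates are uniform in $p$. By (C1), (P2) and the equations \eqref{eq:gk} and \eqref{eq:h}, the bounds $\preceq1$ of (P3) also hold for derivatives involving $s$, on the set $|\xi|\le3$.

\subsection{The profile of the sheets.}

Multiply $A_i(s',q)$ by $\chi(q/M'^2)$, and extend the result to a function $\tilde A_i$ such that $\tilde A_i(s',q+5M'^2)=-\tilde A_i(s',q)$. Then
\[
\tilde A_i=\sum_\varrho A_{i,\varrho}(s')e^{\ii\varrho q},\qquad \varrho\in\frac{\pi}{5M'^2}(2\Z+1).
\]
The oscillatory integral $I_i(\varrho)=w_i\int_\R e^{\ii\varrho w_i\vartheta^k}d\vartheta$ is a positive multiple of $|\varrho|^{-1/k}e^{\ii\pi\operatorname{sign}(\varrho)/(2k)}$. We define the real functions
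\begin{gather*}
F_i^\circ(q,\sigma)=\sum_\varrho e^{\ii\varrho q}\,\frac{|\varrho|}{2\pi I_i(\varrho)}\int_\R A_{i,\varrho}(s')e^{\ii\varrho\sigma s'}ds',\\
F_i(q,\sigma)=\chi(q/L^3)\,\chi(\sigma/L)\,F_i^\circ(q,\sigma).
\end{gather*}
The derivatives of $\tilde A_i$, the size of its support in $s'$ and the numbers $1/|\varrho|$ are all $\preceq1$. Integration by parts therefore gives
\begin{equation}\label{eq:F}
\langle\sigma\rangle^l\,\partial_\sigma^{j}\partial_q^{j'}F_i^\circ\preceq1,\qquad l,j\ge0,\quad j'\in\Z,
\end{equation}
where negative values of $j'$ denote periodic primitives with zero mean.

\begin{lemma}\label{lem:profile}
For $|q|,|s'|\le L$, up to a negligible error,
\[
w_i\iint F_i(q+w_i\vartheta^k-\sigma s',\sigma)\,d\vartheta\,d\sigma=\tilde A_i(s',q).
\]
Moreover $\|\partial_qF_1\|_\infty\ge cL^{-2}$.
\end{lemma}

\pf{Lemma \ref{lem:profile}}
For $|\sigma|\le2L$ we have $|q-\sigma s'|\le3L^2$. So the cutoff in the first variable differs from $1$ only where $w_i\vartheta^k\ge L^3/2$. In each Fourier mode, repeated integrations by parts in the variable $\vartheta^k$ show that it can be removed with a negligible error. The integral in $\vartheta$ then produces the factor $I_i(\varrho)$. By \eqref{eq:F}, the cutoff in $\sigma$ can be removed too, and the integral in $\sigma$ is the Fourier inversion formula.

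The domain of integration has measure at most $CL^2$, and $\tilde A_1(1,1)-\tilde A_1(1,0)=1/2$. This gives the lower bound. \cqfd

Let $\mu_i=\lambda\sin\theta_i\;\omega(s_0,N_i,0)$, which is comparable to $\mu$. At the point $(y_1,h(s,y_1,w,\zeta),w)$ we set
\begin{equation}\label{eq:g}
g_i=a\,\chi(\xi)\,F_i\Big(\mu_i\zeta,\frac{w-w_i}{\eta_1}\Big).
\end{equation}
We extend $g_i$ by zero. It is smooth, because it is supported where $|\zeta|\le CL^3/\mu\ll\eta$ and $|w-w_i|\le2L\eta_1$. In the original variables, let $g=\tau^{-1}(g_1+g_2)$. By (P2), $g$ is supported in a small ball and solves \eqref{eq:gk} with the potential $\bar\Phi$. Moreover
\[
\tau\ell^{-2}\rho[g]=\rho[g_1]+\rho[g_2],
\]
where the right-hand side is computed by \eqref{eq:rho} in the variables $(y,w)$.

In the coordinates $(y_1,w,\zeta)$, the Eulerian derivatives are $\omega^{-1}\partial_\zeta$, $\partial_{y_1}-h_1\omega^{-1}\partial_\zeta$ and $\partial_w-h_w\omega^{-1}\partial_\zeta$. Since $\eta_1^{-1}\le\mu/\omega\le C\lambda$, property (P3) gives
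\begin{equation}\label{eq:gpoint}
\nabla_{y,w}^jg_i\preceq a(\mu/\omega)^j\le Ca\lambda^j .
\end{equation}
Fixed powers of $\ell$ and $\tau$ are $\preceq1$, and $dy=\omega\,dy_1d\zeta$. Hence
\begin{equation}\label{eq:gnorm}
\Gamma[g]\preceq a\lambda L\eta_1=L^{-1},\qquad \|g\|_0\preceq a,\qquad
\|g\|_j\preceq aL^{3/2}\lambda^{j-1/2}\quad(j\ge1).
\end{equation}

\subsection{The sheets create no field away from the contact.}

For $0\le s\le s_0-L\tau_1$, let $\chi_i^{\rm out}=1$. For $|s-s_0|<L\tau_1$, let $\chi_i^{\rm out}=1-\chi\big((y_1-c_i)/(L\eta)\big)$. Put $g_i^{\rm out}=\chi_i^{\rm out}g_i$ and $g_i^{\rm in}=g_i-g_i^{\rm out}$.

\begin{lemma}\label{lem:silent}
For $0\le s<s_0+L\tau_1$, the density $\rho[g_i^{\rm out}]$ is negligible in every $H^j(\R^2)$.
\end{lemma}

\pf{Lemma \ref{lem:silent}}
Its Fourier transform at $\kappa\in\R^2$ is
\[
2\pi a\iiint J^0(|\kappa|w)\,e^{-\ii(\kappa_1y_1+\kappa_2h)}\,F_i\Big(\mu_i\zeta,\frac{w-w_i}{\eta_1}\Big)\chi(\xi)\,\chi_i^{\rm out}\,\omega\,w\,dy_1\,dw\,d\zeta .
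\]
If $s\ge s_0-\delta_0$, we split this integral with the cutoffs $\chi(y_1/2)$ and $1-\chi(y_1/2)$ into a \emph{neck piece} and a \emph{remote piece}. If $s<s_0-\delta_0$, the whole integral is a remote piece. Let $\kappa_0=\lambda L^{-1/2}$ for the neck piece and $\kappa_0=\mu L^{-1/2}$ for the remote piece. We claim that on the support of each piece, with $Q=Q[h]$,
\begin{equation}\label{eq:claim}
\kappa_0\,\omega/\mu\le CL^{-1/2},\qquad \kappa_0\,\eta_1Q\ge cL^{1/2},\qquad \partial^\alpha_{y_1,w}Q\preceq\eta^{-|\alpha|}Q .
\end{equation}
The first bound follows from (P3). On the remote piece, $Q\ge c$ by (P3) and (P4), and the other two bounds follow.

On the neck piece, $|\zeta|\omega\le CL^3/\lambda=C\eta L\tau_1$. So replacing $\zeta$ by $0$ changes $Q$ and its derivatives by $O_\preceq(\eta L\tau_1)$. Moreover, either $s_0-s\ge L\tau_1$, or $|s-s_0|<L\tau_1$ and $d^k\ge L^k/\lambda\ge\eta^{-8}L\tau_1$. In both cases, (P4) and $\partial_sQ\preceq1$ give
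\[
Q\ge c\,(d^k+|s-s_0|+L\tau_1).
\]
This implies the second bound in \eqref{eq:claim}. For $s=s_0$ and $\zeta=0$, the function $Q$ vanishes to order $k$ at $N_i$. Hence
\[
\partial^\alpha Q\preceq d^{(k-|\alpha|)_+}+|s-s_0|+L\tau_1 .
\]
Since $\eta^{|\alpha|}d^{(k-|\alpha|)_+}\le d^k+\eta^k$ and $\eta^k=1/\lambda\le L\tau_1$, the third bound follows.

\emph{Low frequencies, $|\kappa|\le\kappa_0$.} We integrate by parts in $q=\mu_i\zeta$, taking primitives of $F_i^\circ$, which are bounded by \eqref{eq:F}. The $j$-th derivative in $q$ of $\chi(q/L^3)\chi(\xi)\,\omega\, e^{-\ii\kappa_2h}$ is
\[
\preceq\big(L^{-3}+\mu^{-1}+|\kappa|\omega/\mu\big)^j\le CL^{-j/2}.
\]
So the piece is $\preceq L^{-j/2}$ for every $j$.

\emph{High frequencies, $|\kappa|\ge\kappa_0$.} We fix $\zeta$. For $z\ge1$ we have $J^0(z)=\sum_\pm e^{\mp\ii z}j_\pm(z)$, with $|j_\pm^{(l)}(z)|\le C_lz^{-1/2-l}$, see \cite{Watson}. The phases are then $\varphi=\kappa_1y_1+\kappa_2h\pm|\kappa|w$. If $|\kappa_2|\le c|\kappa|$ with $c$ small, then $|\partial_{y_1}\varphi|\ge|\kappa|/2$, and we integrate by parts in $y_1$. Otherwise we use the vector field
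\[
Z=(\kappa_2h_1-\kappa_1)\,\partial_{y_1}-(\kappa_2h_w\mp|\kappa|)\,\partial_w,\qquad\text{for which}\qquad Z\varphi=\kappa_2^2\,Q .
\]
By (P3), \eqref{eq:F} and \eqref{eq:claim}, a derivative in $(y_1,w)$ of the amplitude, of $1/Q$ or of the coefficients of $Z$ costs a factor $\preceq\eta_1^{-1}$. In both cases, each integration by parts therefore gains a factor
\[
\preceq(|\kappa|\eta_1Q)^{-1}\le CL^{-1/2}\kappa_0/|\kappa| .
\]
So the piece is $\preceq L^{-j/2}(\kappa_0/|\kappa|)^j$ for every $j$. Since $\kappa_0\le\lambda$ and $L$ is a fixed positive power of $\lambda$, the lemma follows. \cqfd

\subsection{The field at the vertex.}

\begin{lemma}\label{lem:vertex}
For $|s'|<L$, we have $\|\nabla\rho[g_i^{\rm in}]\|_{L^\infty(\R^2)}\preceq\eta$. Moreover, for every $j$,
\[
\big\|\tau_1\lambda^2\rho[g_i^{\rm in}](s_0+\tau_1s',Y/\lambda)-\tilde A_i(s',Y\cdot e_{\theta_i})\big\|_{C^j(|Y|\le L)}\le C_j\,\eta^{1/2}.
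\]
\end{lemma}

\pf{Lemma \ref{lem:vertex}}
We have
\[
\rho[g_i^{\rm in}](y)=\iint g_i^{\rm in}(y+we_\theta,w)\,w\,dw\,d\theta .
\]
On the support of $g_i^{\rm in}$, the position is within $CL\eta$ of $w_ie_{\theta_i}$, and $|w-w_i|\le2L\eta_1$. So for any $y$, the domain of integration has measure at most $CL^2\eta\eta_1=C\eta^2$. With \eqref{eq:gpoint}, this proves the first claim. Since
\begin{equation}\label{eq:norm}
\tau_1\lambda^2\,a\,\eta\,\eta_1=1,
\end{equation}
it also shows that all the derivatives in $Y$ of the difference in the second claim are $\preceq L^2$. By interpolation, it suffices to prove that this difference is $\preceq L^8\eta$ in the uniform norm.

Let $|Y|\le L$ and $\tilde y=Y/\lambda+we_\theta$. Write $\theta=\theta_i+\eta\vartheta$ and $w=w_i+\eta_1\sigma$. We may restrict the integral to $|\vartheta|\le CL$ and $|\sigma|\le2L$. Near the contact, the graph $\zeta=0$ has a polar equation $|y|=r(s,\theta,w)$. Put $\tilde d=|\theta-\theta_i|+|w-w_i|\le2\eta\langle\vartheta\rangle$. By (P4), $r(s_0,\cdot)$ agrees with \eqref{eq:contact} up to order $k+1$. Since the graph is carried by the flow, $\partial_sr(s_0,\cdot)=V+O_\preceq(\tilde d^{\,k-1})$. By (P1), $V=w-w_i+O_\preceq(\tilde d^{\,2})$. Hence
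\[
r=w-w_i(\theta-\theta_i)^k+(s-s_0)(w-w_i)+O_\preceq\big(\tilde d^{\,k+1}+|s-s_0|\tilde d^{\,2}+|s-s_0|^2\big).
\]
On the other hand, $|\tilde y|=w+Y\cdot e_\theta/\lambda+O(L^2\lambda^{-2})$. The polar angle $\tilde\theta$ of $\tilde y$ is $\theta+O(L/\lambda)$, and $\partial_\theta r\preceq L\eta$. Therefore, with
\[
q_0=Y\cdot e_{\theta_i}+w_i\vartheta^k-\sigma s',
\]
we obtain $\lambda\big(|\tilde y|-r(s,\tilde\theta,w)\big)=q_0+O_\preceq(L^3\eta\langle\vartheta\rangle^k)$. The ratio of the radial distance to the vertical distance from $\tilde y$ to the graph is $\sin\theta_i+O_\preceq(L\eta)$. Thus
\begin{equation}\label{eq:q1}
q_1:=\lambda\sin\theta_i\,\big(\tilde y_2-h(s,\tilde y_1,w,0)\big)=q_0+O_\preceq\big(L^3\eta\langle\vartheta\rangle^k\big).
\end{equation}

Suppose that $\tilde y$ lies on the graph with label $\zeta\in[-\eta,\eta]$. Since the derivatives of $\log\omega$ are $\preceq1$, the choice of $\mu_i$ gives $q_1=\mu_i\zeta\,(1+O_\preceq(L\eta))$. If $\tilde y$ lies on none of these graphs, then $g_i(\tilde y,w)=0$ and $|q_1|\ge c/\eta$.

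It follows from \eqref{eq:q1} that $g_i^{\rm in}(\tilde y,w)$ and $F_i(q_0,\sigma)$ both vanish unless $|\vartheta|^k\le CL^3$. On that set, $\chi(\xi)=1$, $\chi_i^{\rm out}=0$ and $\mu_i\zeta-q_0\preceq L^6\eta$. Using \eqref{eq:F} and \eqref{eq:norm}, we get
\[
\tau_1\lambda^2\rho[g_i^{\rm in}]=w_i\iint F_i(q_0,\sigma)\,d\vartheta\,d\sigma+O_\preceq(L^8\eta).
\]
We conclude with Lemma \ref{lem:profile}. \cqfd

\subsection{The exact solution.}

\pf{Proposition \ref{prop:echo}}
Let $f^a=\bar f+g$, which solves \eqref{eq:gk} with the potential $\bar\Phi$ for $t\ge t_b$. Let $f$ be the solution given by Lemma \ref{lem:local} with
\[
f(t_b)=S_{B'}f^a(t_b).
\]
The only purpose of the mollification is to recover the constants $K_j$ in (C1). Since $B'\gg M$, the difference $f(t_b)-f^a(t_b)$ is negligible in every $C^j$.

The solution $f$ has an \emph{old part}, supported in $v/2\le u\le2-1/B'$, and a \emph{new part}, supported in $\ell/2\le u\le3\ell$. As long as the new part is supported where $\chi_{\mathcal D}=1$, it is also transported by $\chi_{\mathcal D}U[f]$. If moreover $\|\nabla\Phi\|_\infty\le e^{CB}$, then \eqref{eq:Hj} gives
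\begin{equation}\label{eq:loc}
\Big|\frac d{dt}\|f\|_j\Big|\le C_j\,\Theta\,\big(\|f\|_j+e^{C_jB}\big),\qquad
\Theta=\Gamma[f]+\Lambda_{v/2}[f]+\sup_{u\le3\ell}\|\nabla_x(\chi_{\mathcal D}U[f])\|_\infty .
\end{equation}

\emph{Step 1. From $t_b$ to $t_-'$.} By Lemma \ref{lem:silent}, $\Phi[f^a]-\bar\Phi=\Phi[g]$ is negligible in every $H^j$. By (C2) and \eqref{eq:gnorm}, $\int\Gamma[f^a]\,dt\le B+1$. So \eqref{eq:L2} shows that $\|f-f^a\|_0$ is negligible as long as $f$ exists.

Consider the largest interval starting from $t_b$, and contained in $[t_b,t'_-]$, on which $\|f-f^a\|_3\le\lambda^{-A}$. Here $A$ is a large constant. On this interval, $\|\Phi-\bar\Phi\|_{C^2}\le C\lambda^{-A}$. By (P1) and Gronwall's lemma, the trajectories of the new part stay within $e^{CM}\lambda^{1-A}$ of the support of $g$, in the variables of the frame. We fix $A$ so that this is less than $1$. By (P2), the new part then stays in $\{|y|\le CM\}$, and \eqref{eq:loc} applies. By (C2), (P1) and \eqref{eq:sob}, we have $\int\Theta\,dt\le CM$. Hence $\|f\|_j\le\lambda^{C_j}$ for every $j$, and $\|f\|_{C^j}\le\lambda^{C'_j}$ by \eqref{eq:Cj}.

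We interpolate these polynomial bounds with the negligible norm $\|f-f^a\|_0$. This shows that $f-f^a$ is negligible in every $C^j$, which improves the assumed bound. So $f$ exists up to $t_-'$, and $f-f^a$ and $\Phi-\bar\Phi$ are negligible in every $C^j$ on $[t_b,t_-']$.

In the neck, $\partial_{y_2}g_1=a\mu_1\omega^{-1}\partial_qF_1$. Lemma \ref{lem:profile} then gives $\|\nabla_xg(t_-')\|_\infty\ge c\eta^{-1}L^{-2}$. Together with (C1), this proves b).

\emph{Step 2. From $t_-'$ to $t_b'+L\tau'$.} Since $k\ge1000$, this interval has length at most $2L\tau_1=2L^3a\le\lambda^{-0.99}$. By \eqref{eq:gnorm} and (C1),
\[
\|g\|_j\le C_j\lambda^{j-1.49}\quad(j\ge1),\qquad \|f^a\|_j\le C_j\lambda^{j-1.49}\quad(j\ge2).
\]
As long as
\begin{equation}\label{eq:boot}
\int_{t_-'}^t\big(\Gamma[f]+\Lambda_{\ell/4}[f]\big)\,dt\le1,
\end{equation}
inequality \eqref{eq:tame} gives $\|f\|_j\le C_j\lambda^{j-1.49}$ for $j\ge2$. By \eqref{eq:sob} and interpolation, $\Gamma[f]+\Lambda_{\ell/4}[f]\preceq\|f\|_{9/4}\le C\lambda^{0.76}$. So the integral in \eqref{eq:boot} is at most $\lambda^{-0.2}$. Thus $f$ exists, and these bounds hold, on the whole interval.

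Next we use \eqref{eq:L2}, with $\Gamma[f^a]\preceq1$ and $\|\Phi[g]\|_{H^{1/2}}\le C\|g\|_0\preceq a$. It gives $\|f-f^a\|_0\preceq L^3a^2\le\lambda^{-1.99}$. By interpolation with a large $j$, we obtain $\|f-f^a\|_r\le C_r\lambda^{r-1.9}$ for every $r\ge0$. By \eqref{eq:reg} and the embedding $H^{j+1.1}\subset C^j$,
\begin{equation}\label{eq:err}
\|\Phi-\bar\Phi-\rho[g]\|_{C^j}\le C\big(\|f-f^a\|_{j+0.6}+\|g\|_j\big)\le C_j\lambda^{j-1.3},\qquad j\ge1 .
\end{equation}

In the new frame, derivatives of order $j$ are multiplied by $\tau'\ell'^{\,j-2}\preceq\lambda^{1-j}/\eta_1$. So the error \eqref{eq:err} contributes at most $C_j\lambda^{-1/4}$ to each derivative of the new rescaled potential $\Psi'$. The old potential contributes $\tau_1\lambda^2\bar\Psi(s_0+\tau_1s',Y/\lambda)$. For $|s'|,|Y|\le L$, its gradient is $\preceq\tau_1\lambda\,L\tau_1\le\lambda^{-1/2}$, because $\nabla\bar\Psi(s_0,0)=0$ by (P1). Its higher derivatives are $\preceq\tau_1$. The contribution of $\rho[g]$ is given by Lemmas \ref{lem:silent} and \ref{lem:vertex}. Since $\mathcal D'\subset\{|Y|\le L\}$ and $\tilde A_i=A_i$ for $|q|\le M'^2$, we conclude that
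\begin{equation}\label{eq:new}
\big\|\nabla\Psi'(s')-\nabla\big(A_1(s',y_1')+A_2(s',y_2')\big)\big\|_{C^{k'+4}(\mathcal D')}\le C\eta^{1/2},\qquad |s'|\le L .
\end{equation}

We now prove c) for $t\ge t_b$. By Step 1, \eqref{eq:err} and Lemmas \ref{lem:silent} and \ref{lem:vertex}, we have $\|\nabla\Phi-\nabla\bar\Phi\|_\infty\preceq\eta$. Since $\nabla_xf^a\preceq a\lambda=1/\eta$, the right-hand side of \eqref{eq:diff} is $\preceq1$ during Step 2. Hence $\|f-\bar f\|_\infty\preceq L^3a$. By Step 1 and \eqref{eq:boot}, we also have $\|\nabla_xf\|_\infty\preceq a\lambda$. So the $C^{1-3/k}$ norm of $f-\bar f$ in $x$ is $\preceq L^3a\lambda^{1-3/k}=L^3\eta^2$.

\emph{Step 3. Backward from $t_b$ to $0$.} Assume $t_b>0$. By (P5), $g(t_b)$ is supported in $\{|y|\le3\}$, and $\omega=1$ at that time. So \eqref{eq:gpoint} gives
\[
\|g(t_b)\|_{C^j}\preceq a\mu^j=\lambda^{-1+(2j+1)/k}.
\]
In particular $\|f(t_b)\|_{C^j}\preceq1$ for $j\le k/2-1$. By \eqref{eq:L2}, applied with $\bar f$ in place of $f^a$, we have $\|f-\bar f\|_0\preceq a$ as long as $f$ exists.

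Consider the largest subinterval of $[0,t_b]$ ending at $t_b$ on which $\|f-\bar f\|_3\le\lambda^{-1/4}$. For $t\ge t_-$, (C3) shows that the new part stays in $\{|y|\le6\}$. So \eqref{eq:loc} applies, with $\int\Theta\,dt\le CB$. For $t\le t_-$, we use \eqref{eq:tame} instead, since $\int(\Gamma[f]+\|\nabla^2\Phi\|_\infty)\,dt\le CB$ by (C2). Thus $\|f\|_j\preceq1$ for $j\le k/2-1$. By \eqref{eq:Cj}, $\|f\|_{C^j}\preceq1$ for $j\le k/2-3$.

We apply the Gagliardo-Nirenberg inequality in three variables, between $L^1$ and $C^{k/2-3}$. For $j\le k/4$ it gives
\[
\|f-\bar f\|_{C^j}\preceq a^{1-2(j+3)/k}\le\lambda^{-0.49}.
\]
This improves the assumed bound. So $f$ exists on $[0,t_b]$ and satisfies a), and therefore also c) on this interval.

\emph{Step 4. The new stage.} We have $s_1'\le L$ and $L\tau_1\le\delta_0$. So $f$ is defined on $[0,t_b'+\tau's_1']$, which is contained in the interval of $\bar f$. The conditions on $\tau'$ and $\ell'$ in Definition \ref{def:stage} are clear. We take $v'=\ell/2\ge8\ell'$.

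Before $t_-'$, Steps 1 and 3 give $\|\nabla^2\Phi\|_\infty\le e^{CB}$ and $\int\Gamma[f]\,dt\le CB$. Together with \eqref{eq:boot}, this proves (C2) for $B'=e^{B^2}$. Then Lemma \ref{lem:local} ii) gives (C1).

The new model potential vanishes for $s'\le0$, and $CL\eta^{1/2}\le1$. So \eqref{eq:new} gives (C3). It also gives \eqref{eq:stage}, since $C\eta^{1/2}\le e^{-B^4}=\ep'$.

Finally, $f(t_b)$ is an affine function of $p\in\cP'$. By \eqref{eq:L2}, (C1) and interpolation, $f$ depends continuously on $p$ in every $C^j$. \cqfd

\section{Finite time blow-up.}\label{sec:proof}

\pf{Theorem \ref{thm:main}}
Let $k^{(0)}=1000$, $B^{(0)}=B_0(1000)$ and $B^{(n+1)}=\exp\big((B^{(n)})^2\big)$. Let $k^{(n+1)}=k^{(n)}+2$ if $B^{(n+1)}\ge B_0(k^{(n)}+2)$, and $k^{(n+1)}=k^{(n)}$ otherwise. Then $B^{(n)}\ge B_0(k^{(n)})$ for all $n$, and $k^{(n)}\to\infty$. The superscript $(n)$ will denote the quantities attached to the $n$-th step.

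Lemma \ref{lem:start} provides a prepared solution $f^{(0)}$. Applying Propositions \ref{prop:echo} and \ref{prop:prep} alternately, we obtain prepared solutions $f^{(n)}$ of type $(k^{(n)},B^{(n)})$. Their time intervals are nested. The times $t_b^{(n)}$ increase strictly to some $t^*\in(0,1]$, which belongs to all these intervals.

By a), for $n\ge1$ and $j\le k^{(n)}/4$,
\[
\|f^{(n+1)}-f^{(n)}\|_{C^j}\le(\lambda^{(n)})^{-1/3}\qquad\text{on }[0,t_b^{(n)}].
\]
So $f^{(n)}$ converges in every $C^j$, uniformly on compact subsets of $[0,t^*)$. The limit $f$ is a solution, and its regularity in time follows from the equation. It vanishes to infinite order at $u=0$, since each $f^{(n)}$ vanishes near $u=0$. Uniqueness follows from \eqref{eq:L2}. The bounds on $\nabla\Phi$ and on the H\"older norms of $f$ follow by summing c), since $k^{(n)}\to\infty$ and $\eta^{(n)}\le\ep^{(n)}$.

At the time $t_-^{(n+1)}$, b) gives $\|\nabla_xf^{(n+1)}\|_\infty\ge(\eta^{(n)})^{-1/2}$, while $f-f^{(n+1)}=o(1)$ in $C^1$. This proves the first claim in \eqref{eq:blowup}.

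For $n\ge1$, consider the interval $1\le s\le M^{(n)}/2$ of the $n$-th frame. It lies in phase I, where the model potential is $(y_1^2-y_2^2)/2$ for $|y|\le1$. On this interval, $\Phi-\Phi^{(n)}=o(1)$ in $C^2$ by a) and b). Let $e=R^{(n)}(1,0)$. By \eqref{eq:stage}, for large $n$,
\[
(e\cdot\nabla)^2\Phi(t,x)\ge\frac1{2\tau^{(n)}}\qquad\text{for }|x|\le\ell^{(n)} .
\]
So the integral of $|\nabla^2\Phi(t,0)|$ over this interval is at least $M^{(n)}/5$, which proves the third claim. At the same times, $\|\nabla\Phi\|_{C^\alpha}\ge(\ell^{(n)})^{1-\alpha}/(2\tau^{(n)})$. In the notation of Proposition \ref{prop:echo},
\[
\frac{\ell'^{\,1-\alpha}}{\tau'}=\frac{\ell^{1-\alpha}}{\tau}\,\lambda^\alpha\eta_1\ge e^{-B}\lambda^{\alpha-2/k}.
\]
This tends to infinity along the sequence, which proves the second claim. \cqfd

\pf{Theorem \ref{thm:small}}
For $n\ne0$ we have $0<\hat H_T(n)<1$ and $\hat H_T(n)\le C/|n|$. So the multiplier $m(n)=(1-\hat H_T(n))^{-1}$, with $m(0)=1$, satisfies \eqref{eq:m}. Let $f$ be given by Theorem \ref{thm:main}. Its mean $f_{\rm av}(u)$ in $x$ does not depend on time. Adding a function of $u$ alone does not change the drift. Therefore
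\[
F(u)+\frac{\gamma t^*}{T}\big(f(\gamma t^*t,x,u)-f_{\rm av}(u)\big)
\]
solves \eqref{eq:gk}--\eqref{eq:rho} on $[0,1/\gamma)$. Its density has mean $1$, and its potential is $\gamma t^*\Phi[f](\gamma t^*t)$, up to an additive constant. The function $f$ is bounded and vanishes for $u\ge2$, so this solution is positive for small $\gamma$. Any smooth solution with the same datum equals $F$ for $u\ge2$, so uniqueness follows from \eqref{eq:L2}. We take $f_\star=t^*T^{-1}(f(0)-f_{\rm av})$. \cqfd

\appendix
\section{Appendix: The gyro-average of functions of one variable.}

On functions of $y_1$, the gyro-average is given by
\[
J_w\varphi(y_1)=\frac1\pi\int\varphi(z)\,\big(w^2-(z-y_1)^2\big)_+^{-1/2}dz,\qquad J_we^{\ii\varrho y_1}=J^0(\varrho w)\,e^{\ii\varrho y_1}.
\]

\begin{lemma}\label{lem:onto}
The map $\cL$ sends the potentials $A(y_1)$, with $A\in C_c^\infty(\R)$, onto the hyperplane where the component $\partial_2\Psi(0)$ vanishes. Consequently it sends the potentials $A(y_1)+\tilde A(y_2)$, with $A,\tilde A\in C^\infty_c(\R)$, onto $\R^8$.
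\end{lemma}

\pf{Lemma \ref{lem:onto}}
For $\Psi=A(y_1)$, we have $V=\sin\theta\,(J_wA')(w\cos\theta)$. Since $\sin\theta_i\ne0$, the vector $(V,\partial_\theta V,\partial_wV)(\theta_i,w_i)$ is an invertible linear function of the value and the gradient of $J_wA'$ at $N_i$. So we must show that these six linear forms and $A'(0)$ are independent.

Each of them is a compactly supported distribution applied to $A'$. A combination of these distributions which vanishes on every $A'$ is constant, hence zero. On the interval $|z-c_i|<w_i$, the three terms attached to $N_i$ add up to
\[
\big(w_i^2-(z-c_i)^2\big)^{-3/2}\Big[\alpha_i\big(w_i^2-(z-c_i)^2\big)+\beta_i(z-c_i)+\gamma_i\Big],
\]
where $\alpha_i,\beta_i,\gamma_i$ are nonzero multiples of the three coefficients. The five points $0$, $c_1\pm1$ and $c_2\pm2$ are distinct. So the other terms are bounded near the endpoints $c_i\pm w_i$, and this function must be bounded there too. The quadratic polynomial in brackets then has two double roots, and it vanishes. Hence these six coefficients are zero, and so is the seventh. \cqfd

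We denote by $C_0^n(\R\times W)$ the space of $C^n$ functions whose derivatives of order at most $n$ tend to $0$ as $|y_1|\to\infty$.

\begin{lemma}\label{lem:dense}
Let $W\subset(0,\infty)$ be a finite union of disjoint compact intervals, and let $I$ be a neighborhood of $1$. For every $n$, the functions $J_{\nu w}\varphi(y_1)$, with $\varphi\in C_c^\infty(\R)$ and $\nu\in I$, span a dense subspace of $C_0^n(\R\times W)$.
\end{lemma}

\pf{Lemma \ref{lem:dense}}
A continuous linear form on this space can be written $\mathcal T(P)=\sum_{j+l\le n}\int\partial_{y_1}^j\partial_w^lP\,d\pi_{jl}$, with finite measures $\pi_{jl}$. For $\varrho\in\R$ and $\psi\in C^n(W)$, let
\[
\mathcal T_\varrho(\psi)=\sum_{j+l\le n}\int(\ii\varrho)^je^{\ii\varrho y_1}\psi^{(l)}(w)\,d\pi_{jl}.
\]
Suppose that $\mathcal T$ vanishes on the given functions. Then
\[
\int\hat\varphi(\varrho)\,\mathcal T_\varrho\big(J^0(\nu\varrho\,\cdot)\big)\,d\varrho=0\qquad\text{for all }\varphi\in C_c^\infty(\R),\ \nu\in I .
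\]
The second factor is continuous in $\varrho$ and has polynomial growth, so it vanishes identically. It is also an entire function of $\nu$, and all the even Taylor coefficients of $J^0$ are nonzero. Hence, for $\varrho\ne0$, the form $\mathcal T_\varrho$ vanishes on all the polynomials in $w^2$. These are dense in $C^n(W)$, so $\mathcal T_\varrho=0$. Therefore $\mathcal T$ vanishes on all the products $\varphi(y_1)\psi(w)$, which span a dense subspace. We conclude by the Hahn-Banach theorem. \cqfd

\end{document}
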